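\documentclass[12pt]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsthm, amssymb, enumerate, hyperref}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\renewcommand{\H}{\mathbb{H}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Or}{\mathrm{O}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\mult}{\mathrm{mult}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\Ram}{\mathrm{Ram}}
\newcommand{\Tr}{\mathrm{Tr}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{main}{Theorem}

\title[Eigenvalue multiplicities in higher rank]{Hecke characters and eigenvalue multiplicities of arithmetic locally symmetric manifolds}
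\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Laplace eigenvalues of a closed irreducible locally symmetric manifold of noncompact type can have unbounded, and even polynomially growing, multiplicities. For every $n\geq5$, there are infinitely many pairwise incommensurable closed quotients of $\SL_n(\R)/\SO(n)$ on which infinitely many eigenvalues $\lambda$ have multiplicity $\gg\lambda^{(n-4)/2}$. The small multiplicity bound $O(\lambda^\epsilon)$ is therefore false in higher rank. Additionally, we show that unbounded multiplicities occur already on irreducible quotients of $\H^2\times\H^2$.
\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

The \emph{multiplicity} $\mult_M(\lambda)$ of a real number $\lambda$ on a closed Riemannian manifold $M$ is the dimension of the $\lambda$-eigenspace of the nonnegative Laplacian on functions. In this article $M=\Gamma\backslash X$, where $X$ is a symmetric space of noncompact type. We call $M$ \emph{irreducible} if no finite cover of $M$ is a Riemannian product.

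Round spheres and rational flat tori have unbounded multiplicities. The manifolds $\Gamma\backslash X$, on the other hand, have finite isometry groups, and very little is known about their multiplicities. B\'erard \cite{Berard} proved that $\mult_M(\lambda)=O(\lambda^{(d-1)/2}/\log\lambda)$, where $d=\dim M$. This is far from what is expected. Cartier conjectured that the cuspidal spectrum of the modular surface is simple (see \cite{Sarnak,Humphries}). More generally, Silberman and Venkatesh \cite[\S1.4]{SV} record the belief that
\begin{equation}\label{eq:small}
\mult_M(\lambda)\ll_{M,\epsilon}\lambda^\epsilon\quad\text{for every }\epsilon>0 .
\end{equation}
They state it with negative curvature as the model case, and invoke it to motivate the restriction to Hecke eigenfunctions in the quantum unique ergodicity problem for arithmetic quotients of any rank.

Symmetries and character twists give multiplicities which grow with the level of a congruence subgroup (see \cite{Humphries} and the references there). On a fixed manifold they give only a constant lower bound. To our knowledge, no irreducible $M$ was known to have unbounded multiplicities. One difficulty is that eigenvalues can rarely be computed. The classical exception is due to Maass.

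\begin{theorem}\cite{Maass}\label{thm:Maass}
Let $\varepsilon>1$ be the fundamental unit of a real quadratic field. There is a congruence subgroup of $\SL_2(\Z)$ whose cuspidal spectrum contains $\frac14+(\pi x/\log\varepsilon)^2$ for every nonzero $x\in\Z$.
\end{theorem}

It follows that products of surfaces can have large multiplicities, so \eqref{eq:small} is a question about irreducible manifolds. Our purpose is to answer it negatively in higher rank. Let
\[ r_n(N)=\#\Big\{x\in\Z^n \;\Big|\; \sum_j x_j=\sum_j jx_j=0,\ \sum_j x_j^2=N\Big\}. \]

\begin{main}\label{main:SLn}
Let $n\geq4$. There exist infinitely many pairwise incommensurable closed manifolds $M$ covered by $\SL_n(\R)/\SO(n)$, each with constants $c_0,c_1>0$, such that
\[ \mult_M(c_0+c_1N)\geq \frac{r_n(N)}{n!}\quad\text{for every integer }N\geq0. \]
In particular $\mult_M$ is unbounded, and
\[ \limsup_{\lambda\to\infty}\frac{\mult_M(\lambda)}{\lambda^{(n-4)/2}}>0. \]
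\end{main}

Thus \eqref{eq:small} fails for every $n\geq5$, and no exponent independent of the dimension can replace $\epsilon$. A second construction reaches rank two.

\begin{main}\label{main:division}
\leavevmode
\begin{enumerate}[(i)]
\item Let $D$ be a central division algebra of degree $n\geq3$ over a number field, split at all infinite places. There are a closed congruence manifold $M$ defined by $\SL_1(D)$ and a constant $c>0$ such that
\begin{equation}\label{eq:divisor}
\mult_M(\lambda)\geq\exp\Big(\frac{c\log\lambda}{\log\log\lambda}\Big)\quad\text{for an unbounded set of }\lambda.
\end{equation}
\item For every $r\geq2$, there exist infinitely many pairwise incommensurable closed irreducible manifolds covered by $(\H^2)^r$ which satisfy \eqref{eq:divisor}.
\item There exist infinitely many pairwise incommensurable closed irreducible manifolds $M$ covered by $(\H^2)^4$, each with a constant $c>0$, such that $\mult_M(1+cN)\geq N/2$ for every odd $N\geq1$.
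\end{enumerate}
\end{main}

Here each factor $\H^2$ has curvature $-1$. For some symmetric spaces, polynomial growth occurs in every commensurability class.

\begin{main}\label{main:SO}
Let $p>q\geq3$ with $p+q$ odd. Every closed manifold covered by the symmetric space of $\SO(p,q)$ has a finite cover $M$ such that $\mult_M$ is unbounded and $\limsup_{\lambda\to\infty}\mult_M(\lambda)/\lambda^{(q-3)/2}>0$.
\end{main}

We remark that Theorems \ref{main:SLn} and \ref{main:division} are unconditional. Theorem \ref{main:SO} uses the endoscopic classification \cite{Arthur,Ishimoto} and shares its dependence on the twisted weighted fundamental lemma (see \cite{AGIKMS}). Our results do not decide \eqref{eq:small} in rank one, nor its analogue for joint eigenspaces of all invariant differential operators.

The main ingredients are local-global principles for the existence of automorphic representations. For Theorem \ref{main:SLn} this is the Rallis inner product formula, and for Theorem \ref{main:division} it is automorphic induction followed by the Jacquet--Langlands correspondence. For quaternion algebras, the eigenvalues produced by the latter construction were used by Bartel and Page \cite{BP} to compare the spectra of Vign\'eras orbifolds.

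The idea of the argument is to begin with an algebraic torus, and then choose the local data so that a whole lattice of its characters lifts to one manifold. The spectral parameters of the lifts fill a translate of a lattice in Euclidean space. In general the squared length is a quadratic polynomial on this lattice with no rationality properties. We arrange that it is, up to scale and an additive constant, an integral form on a large sublattice. For Theorem \ref{main:SLn} the torus is a power of the norm one torus of a Salem number. We use a Salem number whose field is unramified over its totally real subfield at all finite places, so that no local obstruction appears in any of the $n-1$ successive theta lifts.

The article is organized as follows. Section \ref{s:prelim} contains background on spectral parameters, arithmetic manifolds, and Salem numbers. In Section \ref{s:lifting} we state the lifting theorems that we need. In Section \ref{s:realizing} we construct manifolds whose spectral parameters contain a translate of a lattice. The three theorems are deduced in Section \ref{s:mult}.

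\section{Preliminaries}\label{s:prelim}

Throughout, $k$ is a number field with ad\`ele ring $\A=k_\infty\times\A_f$, and $[G]=G(k)\backslash G(\A)$. All characters are unitary.

\subsection{Spectral parameters}

Let $X$ be a symmetric space of noncompact type, with Cartan subspace $\fa$, Weyl group $W$, and half sum of positive roots $\rho$. The characters of the algebra of invariant differential operators on $X$ are parametrized by $\nu\in\fa^*_\C/W$. We normalize the parameter so that real $\nu$ correspond to unitary principal series. The Laplace eigenvalue for $\nu\in\fa^*$ is then $|\rho|^2+|\nu|^2$ (see \cite{Helgason}).

We say that $M=\Gamma\backslash X$ \emph{realizes} $\nu$ if it carries a nonzero joint eigenfunction with parameter $\nu$. Joint eigenfunctions with distinct characters are linearly independent, which gives the following.

\begin{lemma}\label{lem:count}
If $M$ realizes every element of a set $P\subseteq\fa^*$, then for every $R\geq0$
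\[ \mult_M(|\rho|^2+R)\geq\frac{\#\{\nu\in P\mid |\nu|^2=R\}}{|W|}. \]
\end{lemma}

\subsection{Spherical functions}

Let $F$ be $\R$ or a $p$-adic field. Let $H_m=\GL_m(F)$, and let $U_m$ be $\Or(m)$ or $\GL_m(\cO_F)$. A function on $H_m$ is \emph{bi-invariant} if it is invariant under $U_m$ on both sides. By the Cartan decomposition, such a function is invariant under the transposition $g\mapsto g^\top$.

For $\nu\in\R^m$, let $\Xi_\nu$ be the spherical function of the representation unitarily induced from $|\cdot|^{i\nu_1}\otimes\dots\otimes|\cdot|^{i\nu_m}$. We call $\nu$ the \emph{parameter} of this representation. For $u\in\R$ we write $\nu+u$ for $(\nu_1+u,\dots,\nu_m+u)$. We have
\[ |\Xi_\nu|\leq\Xi_0,\qquad \Xi_\nu(g^{-1})=\overline{\Xi_\nu(g)},\qquad \Xi_{\nu+u}=\Xi_\nu|\det|^{iu}. \]
A compactly supported bi-invariant function $T$ acts on the spherical vector by the scalar $\widehat T(\nu)=\int T\,\Xi_\nu$, and these scalars determine $\nu$ up to permutation.

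The \emph{standard function} on $F^\ell$ is $e^{-\pi|x|^2}$ if $F=\R$, and the characteristic function of $\cO_F^\ell$ otherwise. If $\phi$ is the standard function on $m\times m$ matrices, then by \cite{GJ}
\begin{equation}\label{eq:GJ}
\int_{H_m}\phi(a)|\det a|^{(m+1)/2}\,\Xi_\nu(a)\,da=c\prod_{j=1}^m\zeta_F(1+i\nu_j)\neq0.
\end{equation}
Here $c>0$, $\zeta_F$ is the local zeta function, and the integral converges absolutely.

\subsection{Arithmetic manifolds}

Let $G$ be a connected reductive $k$-group. Assume that its derived group $G^1$ is absolutely almost simple and $k$-anisotropic, and that $G^1(k_\infty)$ is noncompact. Let $X$ be the symmetric space of $G^1(k_\infty)$, and let $K_\infty$ be a maximal compact subgroup of $G(k_\infty)$. If $\Gamma\subset G^1(k)$ is a torsion-free congruence subgroup, then $\Gamma\backslash X$ is a closed irreducible manifold, called a \emph{congruence manifold defined by $G^1$}.

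\begin{lemma}\label{lem:level}
Let $K_f\subset G(\A_f)$ be a compact open subgroup. There is a congruence manifold $M$ defined by $G^1$ with the following property. If an irreducible automorphic representation $\pi$ of $G$ has a nonzero $K_\infty K_f$-fixed vector, then $M$ realizes the restriction to $\fa$ of the parameter of $\pi_\infty$.
\end{lemma}

\begin{proof}
Write $G(\A)$ as a finite union of sets $G(k)G(k_\infty)g_iK_f$ with $g_i\in G(\A_f)$. Choose a torsion-free congruence subgroup $\Gamma\subset G^1(k)$ contained in every $g_iK_fg_i^{-1}$. Let $f\in\pi$ be a nonzero fixed vector. For some $i$, the function $g\mapsto f(gg_i)$ on $G(k_\infty)$ is nonzero. It is left $\Gamma$-invariant and right $K_\infty$-invariant, and it transforms by a character under the center $Z$. Since $G(k_\infty)=Z(k_\infty)G^1(k_\infty)K_\infty$, its restriction to $G^1(k_\infty)$ is nonzero. This restriction is the required eigenfunction on $\Gamma\backslash X$.
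\end{proof}

We say that a family of automorphic representations has \emph{bounded level} if all its members have nonzero vectors fixed by a single $K_f$. This holds if there is a finite set of places outside which all members are unramified, and at each finite place of that set their local components lie in finitely many Bernstein components.

\subsection{Salem numbers and characters}

Let $k$ be totally real with a distinguished real place $v_0$. We call a quadratic extension $L/k$ a \emph{Salem extension} if $v_0$ is the only infinite place of $k$ which splits in $L$. Let $G_1$ be the norm one torus of $L/k$, so that $G_1(k_{v_0})=\R^\times$. Let $K_1$ be the maximal compact subgroup of $G_1(\A)$.

By Dirichlet's theorem, the units of $L$ of relative norm one form a group $\pm\varepsilon_0^{\Z}$ with $\varepsilon_0>1$. The number $\varepsilon_0$ is a Salem number: all its conjugates other than $\varepsilon_0^{\pm1}$ lie on the unit circle. Put $\kappa=2\pi/\log\varepsilon_0$.

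\begin{lemma}\label{lem:xi}
For every $x\in\Z$ there is a character $\xi_x$ of $[G_1]$ which is trivial on $K_1$ and whose component at $v_0$ is $|\cdot|^{i\kappa x}$.
\end{lemma}

\begin{proof}
The open subgroup $G_1(k_{v_0})K_1$ meets $G_1(k)$ in $\pm\varepsilon_0^\Z$, on which $y\mapsto|y_{v_0}|^{i\kappa x}$ is trivial. We get a character of an open subgroup of the abelian group $[G_1]$, and we extend it.
\end{proof}

\section{Lifting automorphic representations}\label{s:lifting}

In this section we collect the results from class field theory and the theory of automorphic forms which will be used. We write $\eta$ for the quadratic character attached to a quadratic extension $L/k$, and $z\mapsto\bar z$ for its conjugation.

\subsection{Division algebras}

We need two forms of the Grunwald--Wang theorem.

\begin{theorem}\cite[Chapter X]{AT}\label{thm:GW}
Let $S$ be a nonempty finite set of finite places of $k$.
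\begin{enumerate}[(i)]
\item For every $n$ there is a cyclic extension of $k$ of degree $n$ with local degree $n$ at each $v\in S$, in which all infinite places split completely.
\item Given finite order characters of $k_v^\times$ for $v\in S$, there is a finite order Hecke character with these components which is trivial on $k_\infty^\times$.
\end{enumerate}
\end{theorem}

A character of a cyclic extension is \emph{regular} if its Galois conjugates are distinct.

\begin{theorem}\cite{AC,Henniart}\label{thm:AI}
Let $L/k$ be cyclic of degree $n$ and let $\chi$ be a regular Hecke character of $L$. There is a cuspidal representation $I(\chi)$ of $\GL_n(\A)$ whose Langlands parameter at each place $v$ is $\bigoplus_{w|v}\mathrm{Ind}_{L_w}^{k_v}\chi_w$. In particular, $I(\chi)_v$ is supercuspidal if $v$ is finite, $L\otimes k_v$ is a field, and $\chi_v$ is regular.
\end{theorem}

\begin{theorem}\cite{Badulescu}\label{thm:JL}
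Let $D$ be a central division algebra of degree $n$ over $k$, split at all infinite places. Let $\pi$ be a cuspidal representation of $\GL_n(\A)$ which is supercuspidal at each $v\in\Ram(D)$. There is an automorphic representation of $D^\times$ whose component at $v$ is $\pi_v$ for $v\notin\Ram(D)$, and is the local Jacquet--Langlands transfer of $\pi_v$ for $v\in\Ram(D)$.
\end{theorem}

\subsection{Unitary groups}

Let $L/k$ be a quadratic extension and let $G_\ell$ be the unitary group of the form $\sum x_j\bar y_j$ on $L^\ell$. Assume that some real place of $k$ does not split in $L$, so that $[G_\ell]$ is compact. Choose a nontrivial character $\psi$ of $\A/k$, an element $\delta\in L^\times$ with $\bar\delta=-\delta$, and a Hecke character $\mu$ of $L$ which restricts to $\eta$ on $\A^\times$.

The group $G_\ell$ preserves the symplectic form $\Tr_{L/k}(\delta\sum x_j\bar y_j)$, for which $L^\ell=k^\ell\oplus\delta k^\ell$ is a polarization. These data define a Weil representation $\omega_\ell$ of $G_\ell(\A)$ on the Schwartz space $\mathcal S(\A^\ell)$. It has the following standard properties \cite{GR,Kudla,HKS}.

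\begin{enumerate}
\item[(W1)] The functional $\Theta(\phi)=\sum_{x\in k^\ell}\phi(x)$ is $G_\ell(k)$-invariant. The restriction of $\omega_{\ell+\ell'}$ to $G_\ell\times G_{\ell'}$ is $\omega_\ell\otimes\omega_{\ell'}$. Changing $\mu$ twists all the $\omega_\ell$ by $\xi\circ\det$ for a character $\xi$ of $[G_1]$, and every $\xi$ arises.
\item[(W2)] Suppose $v$ splits in $L$, so that $G_\ell(k_v)=\GL_\ell(k_v)$. After a change of polarization, which commutes with $\phi(x)\mapsto\phi(-x)$, we have
\[ \omega_\ell(g)\phi(x)=\mu_v(\det g)|\det g|^{1/2}\phi(xg). \]
Here $\mu_v$ denotes a character of $k_v^\times$ which is independent of $\ell$.
\item[(W3)] If $v$ is real and does not split, then $G_\ell(k_v)=\U(\ell)$ acts on a suitable Gaussian through a character of the determinant.
\item[(W4)] Suppose $v$ is odd and inert, and the lattice $\fp_v^j\cO_{L,v}^\ell$ is self-dual with respect to $\psi_v$ and the symplectic form. Then $G_\ell(\cO_v)$ acts on the characteristic function of $\fp_v^j\cO_v^\ell$ through a character of the determinant. This character is trivial exactly when $\mu$ is unramified at $v$.
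\end{enumerate}

The tensor product maps $G_m\times G_{m+1}$ to $G_{m(m+1)}$. The pullback $\omega$ of $\omega_{m(m+1)}$ is a Weil representation of this dual pair. For $\phi$ in its space and an automorphic form $f$ on $G_m$, put
\[ \theta_\phi(g,h)=\Theta(\omega(g,h)\phi),\qquad \theta_\phi(f)(h)=\int_{[G_m]}\theta_\phi(g,h)\overline{f(g)}\,dg. \]

The following is the Rallis inner product formula for an anisotropic target. It rests on the Siegel--Weil formula of Ichino \cite{Ichino}.

\begin{theorem}\cite[Theorem 1.2]{GQT}\label{thm:Rallis}
Let $\pi\subset L^2([G_m])$ be irreducible, and let $f=\otimes f_v\in\pi$ and $\phi=\otimes\phi_v$. Let $S$ be a finite set containing the infinite and dyadic places, outside which all the data are unramified. Suppose that for each $v\in S$ the integral
\[ Z_v=\int_{G_m(k_v)}\langle\omega(g,1)\phi_v,\phi_v\rangle\,\overline{\langle\pi_v(g)f_v,f_v\rangle}\,dg \]
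converges absolutely and is nonzero. Then $L^S(s,\pi\times\chi)$ is finite at $s=1$ and
\[ \|\theta_\phi(f)\|^2=c\,L^S(1,\pi\times\chi)\prod_{v\in S}Z_v,\qquad c\neq0. \]
Here $L^S$ is the partial standard $L$-function, and $\chi$ is the Hecke character of $L$ which defines the splitting over $G_m$.
\end{theorem}

In \cite{GQT} the formula is written with local doubling integrals, evaluated at $s=\frac12$. Their integrands differ from those of the $Z_v$ by the power $s-\frac12$ of a bounded positive function. They therefore tend to $Z_v$ as $s$ decreases to $\frac12$.

We also need the unramified local correspondence.

\begin{proposition}\cite[Chapters 3 and 5]{MVW}\label{prop:unram}
Suppose that the lift of $\pi$ has nonzero projection to an irreducible $\pi'\subset L^2([G_{m+1}])$. There are Hecke characters $\alpha,\beta$ of $L$ such that, for almost all $v$, the base change of $\pi'_v$ to $\GL_{m+1}(L\otimes k_v)$ is obtained from that of $\pi_v$ by twisting by $\alpha_v$ and adjoining $\beta_v$.
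\end{proposition}

\subsection{Orthogonal groups}

The next result is used only for Theorem \ref{main:SO}.

\begin{theorem}\cite{Arthur,Ishimoto}\label{thm:AMF}
Let $V$ be a quadratic space of dimension $2m+1$ over $k$. Let $I_1,\dots,I_m$ be distinct, everywhere tempered, cuspidal representations of $\GL_2(\A)$ with trivial central character. Let $\Pi_v$ be the $L$-packet of $\SO(V)(k_v)$ attached to the sum of the Langlands parameters of the $I_{j,v}$. Each $\pi_v\in\Pi_v$ determines a character $e(\pi_v)$ of $(\Z/2\Z)^m$, and the following hold.
\begin{enumerate}[(i)]
\item Each $\Pi_v$ is finite, and it is nonempty if $\SO(V)$ splits over $k_v$. For almost all $v$ it contains an unramified member, whose character is trivial.
\item The value of $e(\pi_v)$ at $(1,\dots,1)$ is a sign depending only on $V\otimes k_v$. The product of these signs is $1$.
\item If $v$ is finite and the $I_{j,v}$ are distinct and supercuspidal, then every character with the value prescribed in (ii) is of the form $e(\pi_v)$.
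\item If $\pi_v\in\Pi_v$ is unramified for almost all $v$ and $\prod_ve(\pi_v)=1$, then $\otimes\pi_v$ occurs in the discrete spectrum of $\SO(V)$.
\end{enumerate}
\end{theorem}

\section{Realizing lattices of spectral parameters}\label{s:realizing}

In this section we construct manifolds which realize every point of a lattice in $\fa^*$, or of a translate of one. The work is divided according to the type of the group in Propositions \ref{prop:division}, \ref{prop:unitary}, and \ref{prop:orthogonal}. Division algebras are the easiest case, while unitary groups take the most work.

\subsection{Division algebras}

Let $L/k$ be cyclic of degree $n\geq2$, with all infinite places split completely. Let $D$ be a central division algebra of degree $n$ over $k$, split at all infinite places. For $\SL_1(D)$ we may identify
\[ \fa^*=\Big\{(\nu_w)\in\prod_{w|\infty}\R \;\Big|\; \sum_{w|v}\nu_w=0\text{ for every infinite place $v$ of }k\Big\}, \]
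where $w$ runs over the infinite places of $L$. Using normalized absolute values, put
\[ \Lambda(L/k)=\Big\{\nu\in\fa^*\;\Big|\;\prod_{w|\infty}|u|_w^{i\nu_w}=1\text{ for all }u\in\cO_L^\times\Big\}. \]
By Dirichlet's theorem, the same condition defines a Galois-stable lattice in the hyperplane $\sum\nu_w=0$. The space $\fa^*$ is the kernel of the operator $\sum_{\sigma\in\mathrm{Gal}(L/k)}\sigma$, which preserves that lattice. Hence $\Lambda(L/k)$ is a lattice of full rank in $\fa^*$. It is stable under every automorphism of $L$ which maps $k$ to itself.

\begin{proposition}\label{prop:division}
Suppose that $L\otimes k_v$ is a field for every $v\in\Ram(D)$. Then some congruence manifold defined by $\SL_1(D)$ realizes every element of $\Lambda(L/k)$.
\end{proposition}

\begin{proof}
Let $v\in\Ram(D)$. The logarithm identifies a small Galois-stable open subgroup of $\cO_{L,v}^\times$ equivariantly with an additive lattice in $L_v$. If $y$ generates $L_v$ over $k_v$ and $b\in k_v$ is large, then $z\mapsto\psi_v(\Tr(byz))$ is a regular character of this lattice, where $\psi_v$ is any nontrivial additive character. Hence $L_v^\times$ has a finite order character whose restriction to the units is regular. By Theorem \ref{thm:GW}, these are the components of a Hecke character $\chi_0$ of $L$ which is trivial at infinity.

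For $\nu\in\Lambda(L/k)$, the character $\prod_w|\cdot|_w^{i\nu_w}$ of $L_\infty^\times$ is trivial on $\cO_L^\times$. It therefore extends to a Hecke character $\xi_\nu$ which is unramified at all finite places. The product $\chi_0\xi_\nu$ is regular at each $v\in\Ram(D)$. By Theorems \ref{thm:AI} and \ref{thm:JL}, $I(\chi_0\xi_\nu)$ transfers to an automorphic representation $\pi_\nu$ of $D^\times$. Its component at infinity is spherical with parameter $\nu$.

At the finite places, varying $\nu$ changes $\chi_0\xi_\nu$ only by unramified characters. An unramified character of $L_w^\times$ is the composite of the norm with an unramified character of $k_v^\times$. Thus the Bernstein component of $\pi_{\nu,v}$ does not depend on $\nu$. Moreover $\pi_{\nu,v}$ is unramified wherever $D$, $L$, and $\chi_0$ are. The family has bounded level, and Lemma \ref{lem:level} applies.
\end{proof}

\subsection{Unitary groups}\label{ss:unitary}

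We fix the following notation for this subsection.
\begin{itemize}
\item $A\geq1$ an odd integer, and $R(y)=(y-A)(y^2-4)-1$.
\item $\tau>2$ a root of $R$, and $k=\Q(\tau)$ with the corresponding real place $v_0$.
\item $\varepsilon>1$ with $\varepsilon+\varepsilon^{-1}=\tau$, and $L=k(\varepsilon)$.
\item $G_\ell$ the unitary group of $\sum x_j\bar y_j$ on $L^\ell$.
\item $\psi$ a nontrivial character of $\A/k$, with conductor $\fp_v^{-d_v}$ at each finite place $v$.
\end{itemize}
Polynomials of this shape were used by Gross and McMullen \cite{GM} to construct unramified Salem numbers.

\begin{lemma}\label{lem:field}
The field $k$ is totally real and cubic, and $L/k$ is a Salem extension. It is unramified at every finite place and split at every dyadic place. As $A$ varies, infinitely many nonisomorphic fields $k$ occur.
\end{lemma}

\begin{proof}
We have $R\equiv y^3+y^2+1\bmod2$, which is irreducible. So $k$ is cubic and $2$ is inert in $k$. Since $R(\pm2)=-1$ and $R(0)=4A-1>0$, there is one root in each of $(-2,0)$, $(0,2)$, and $(2,\infty)$. Hence $L=k(\sqrt{\tau^2-4})$ is a Salem extension.

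The discriminant $\tau^2-4$ of $y^2-\tau y+1$ is a unit, because $(\tau-A)(\tau^2-4)=1$. Thus $L/k$ is unramified at all finite places. The number $2$ is totally positive and is a unit at all odd places. The product formula $\prod_v\eta_v(2)=1$ now shows that the prime $(2)$ splits in $L$.

Finally, $\tau+2$ and $\tau-2$ are units with difference $4$. By Siegel's theorem on unit equations, a given number field contains only finitely many such pairs. Since $\tau$ determines $A$, the last claim follows.
\end{proof}

Let $v_1,v_2$ be the other real places of $k$. Then $G_\ell(k_\infty)=\GL_\ell(\R)\times\U(\ell)\times\U(\ell)$, and we put
\[ K_\ell=\Or(\ell)\times\U(\ell)\times\U(\ell)\times\prod_{v\nmid\infty}G_\ell(\cO_v). \]

\begin{proposition}\label{prop:unitary}
There is $t\in\R$ with the following property. For every $n\geq1$ and every $x\in\Z^n$, some irreducible automorphic representation of $G_n$ has a nonzero $K_n$-fixed vector and has parameter
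\begin{equation}\label{eq:parameter}
\nu_j=\kappa x_j+(2j-n-1)t,\qquad 1\leq j\leq n,
\end{equation}
at $v_0$.
\end{proposition}

We will need three lemmas. The first provides a theta kernel of level one.

\begin{lemma}\label{lem:vector}
One can choose $\delta$ and $\mu$ so that every $\omega_\ell$ has a $K_\ell$-fixed vector $\phi_\ell=\otimes\phi_{\ell,v}$ of the following kind. At split places, $\phi_{\ell,v}$ is the standard function in the model of {\rm(W2)}. At the other places, it is the function in {\rm(W3)} or {\rm(W4)}.
\end{lemma}

\begin{proof}
Take the finite inert places with $d_v$ odd, and add $v_1$ if necessary to get a set of even cardinality. By \cite[71:19]{OMeara}, there is $b\in k^\times$ such that $\eta_v(b)=-1$ exactly on this set. Put $\delta=b(\varepsilon-\varepsilon^{-1})$. The second factor is a unit, so $\ord_v(\delta)+d_v$ is even at every finite inert place $v$. The lattice $\fp_v^j\cO_{L,v}^\ell$ with $2j=-\ord_v(\delta)-d_v$ is then self-dual. All inert places are odd by Lemma \ref{lem:field}, so (W4) applies to each of them.

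Start with any $\mu$, and define $\phi_\ell$ as in the statement. Then $\phi_\ell=\phi_1^{\otimes\ell}$. By (W1)--(W4), the group $K_\ell$ acts on $\phi_\ell$ through $\xi\circ\det$, where $\xi$ is a character of $K_1$ independent of $\ell$.

We claim that $\xi$ is trivial on $K_1\cap G_1(k)=\{\pm1\}$. The operator $\omega_1(-1)$ and the operator $\phi(x)\mapsto\phi(-x)$ induce the same automorphism of the Heisenberg group, so they differ by a scalar. Both preserve $\Theta$, so they are equal. Every $\phi_{1,v}$ is even, and hence $\xi(-1)=1$.

It follows that $\xi$ extends to a character of $[G_1]$. By (W1) we can change $\mu$ so as to twist every $\omega_\ell$ by $\xi^{-1}\circ\det$.
\end{proof}

We keep this choice of $\delta$ and $\mu$. At each split place $v$, the character in (W2) is trivial on the maximal compact subgroup of $k_v^\times$. So $\mu_v=|\cdot|^{it_v}$ for some $t_v\in\R$, and we put $t=t_{v_0}$.

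Let $F=k_v$ for such a place, and identify $F^{m(m+1)}$ with the space of $m\times(m+1)$ matrices $Y$. By (W2),
\begin{equation}\label{eq:twist}
\omega(g,h)=|\det g|^{i(m+1)t_v}|\det h|^{imt_v}\,\omega^0(g,h),
\end{equation}
where
\[ \omega^0(g,h)\phi(Y)=|\det g|^{(m+1)/2}|\det h|^{m/2}\phi(g^\top Yh). \]
The next lemma is a version of the well-known spherical correspondence for general linear groups. We include a proof which treats real and dyadic places along with the others.

\begin{lemma}\label{lem:split}
Let $\phi$ be the standard function on $m\times(m+1)$ matrices over $F$.
\begin{enumerate}[(i)]
\item For every bi-invariant $T\in C_c^\infty(H_{m+1})$ there is a bi-invariant $T'\in C_c^\infty(H_m)$ such that $\widehat{T'}(\nu)=\widehat T(\nu,0)$ for all $\nu\in\R^m$ and
\[ \int T(h)\,\omega^0(1,h)\phi\,dh=\int T'(g)\,\omega^0(g,1)\phi\,dg. \]
\item For $\nu\in\R^m$, the integral $\int_{H_m}\langle\omega^0(g,1)\phi,\phi\rangle\,\overline{\Xi_\nu(g)}\,dg$ converges absolutely and is nonzero.
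\end{enumerate}
\end{lemma}

\begin{proof}
Let $Y_0=(1_m\ \ 0)$. The matrices of rank $m$ form the dense set $H_mY_0U_{m+1}$. A continuous right $U_{m+1}$-invariant function $\varphi$ is therefore determined by
\[ \varphi^\flat(a)=|\det a|^{(m+1)/2}\varphi(aY_0),\qquad a\in H_m. \]
Write $\Phi=\phi^\flat$. This function is bi-invariant, and $(\omega^0(g,1)\phi)^\flat(a)=\Phi(g^\top a)$.

(i) Let $P\subset H_{m+1}$ be the group of matrices $p=\left(\begin{smallmatrix}b&0\\ *&z\end{smallmatrix}\right)$ with $b\in H_m$ and $z\in F^\times$. Then $Y_0p=bY_0$, and the modulus character is $\delta_P(p)=|\det b|^{-1}|z|^m$. Write $dh=dp\,du$ for $h=pu\in PU_{m+1}$, with $dp$ a left Haar measure and $du$ a probability measure. Define $T'$ by requiring
\[ \int_{H_m}T'(b)\Psi(b)\,db=\int_PT(p)\delta_P(p)^{1/2}\Psi(b)\,dp \]
for all continuous $\Psi$. Taking $\Psi=\Xi_\nu$ and inducing in stages gives $\widehat{T'}(\nu)=\widehat T(\nu,0)$.

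If $\varphi$ is the left side of the identity in (i), then
\[ \varphi^\flat(a)=\int_PT(p)|\det b|^{-1/2}|z|^{m/2}\Phi(ab)\,dp=\int_{H_m}T'(b)\Phi(ab)\,db. \]
This is a bi-invariant function of $a$, so we may replace $a$ by $a^\top$. Since $\Phi(a^\top b)=\Phi(b^\top a)$, we obtain the right side of the identity.

(ii) In the coordinates $Y=aY_0u$, additive Haar measure is $c|\det a|^{m+1}da\,du$ with $c>0$. Hence $\langle\omega^0(g,1)\phi,\phi\rangle=c\int\Phi(g^\top a)\Phi(a)\,da$. After the substitution $b=g^\top a$, the integral becomes
\[ c\iint\Phi(b)\Phi(a)\,\overline{\Xi_\nu(ba^{-1})}\,db\,da=c\,\Big|\int\Phi(a)\,\Xi_\nu(a)\,da\Big|^2, \]
by the functional equation of $\Xi_\nu$. This is finite and nonzero by \eqref{eq:GJ}. For $\nu=0$ all the integrands are nonnegative, and $|\Xi_\nu|\leq\Xi_0$ gives absolute convergence in general.
\end{proof}

\begin{definition}
An irreducible $\pi\subset L^2([G_m])$ is \emph{good} if
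\begin{enumerate}[(a)]
\item $\pi$ has a nonzero $K_m$-fixed vector,
\item at every split place $v$, the representation $\pi_v$ has a real parameter $\nu_v\in\R^m$,
\item there are Hecke characters $\alpha_1,\dots,\alpha_m$ of $L$ such that the base change of $\pi_v$ is $\alpha_{1,v}\boxplus\dots\boxplus\alpha_{m,v}$ for almost all $v$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:step}
If $G_m$ has a good representation with parameter $\nu$ at $v_0$, then $G_{m+1}$ has a good representation with parameter $(\nu_1-t,\dots,\nu_m-t,\,mt)$ at $v_0$.
\end{lemma}

\begin{proof}
Let $\pi$ be the given representation. Its $K_m$-fixed vectors form a line, spanned by a factorizable vector $f$. Let $\phi=\phi_{m(m+1)}$. The tensor product maps $K_m\times K_{m+1}$ into $K_{m(m+1)}$, so $\theta_\phi(f)$ is $K_{m+1}$-invariant.

We first show that $\theta_\phi(f)\neq0$. Let $S$ consist of the three real places, the place $(2)$, and the finite split places with $\ord_v(\delta)+d_v\neq0$. Outside $S$ the local data are isomorphic to unramified data. Indeed, the Weil representation is unchanged when a scalar is moved from $\psi_v$ to $\delta$. At an inert place, the self-dual lattice is moreover carried to the standard one by a scalar, which commutes with both groups.

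At $v_1$ and $v_2$ the group is compact and fixes $\phi_v$ and $f_v$, so $Z_v>0$. The other places of $S$ are split. There $Z_v$ converges absolutely and is nonzero, by \eqref{eq:twist} and Lemma \ref{lem:split}(ii) applied to $\nu_v-(m+1)t_v$.

By (c), the function $L^S(s,\pi\times\chi)$ is a product of partial Hecke $L$-functions of unitary characters and finitely many local $L$-factors. The former have no zero at $s=1$, and the latter have no zeros at all. Theorem \ref{thm:Rallis} now gives $\theta_\phi(f)\neq0$.

We next compute the parameter at a split place $v$. Let $T$ and $T'$ be as in Lemma \ref{lem:split}(i), and put
\[ T_1=T|\det|^{-imt_v},\qquad T_1'=T'|\det|^{-i(m+1)t_v}. \]
By \eqref{eq:twist}, applying $T_1$ to $\theta_\phi(g,h)$ in the variable $h$ is the same as applying $T_1'$ in the variable $g$. Since $\nu_v$ is real, we have
\[ \int T_1'(y)\overline{f(gy^{-1})}\,dy=\widehat{T_1'}(\nu_v)\overline{f(g)}. \]
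Thus $T_1$ acts on $\theta_\phi(f)$ by the scalar
\[ \widehat{T_1'}(\nu_v)=\widehat T\big(\nu_v-(m+1)t_v,\,0\big)=\widehat{T_1}(\nu_v-t_v,\,mt_v). \]

The space $L^2([G_{m+1}])$ decomposes discretely. Choose an irreducible summand $\pi'$ to which $\theta_\phi(f)$ has nonzero projection. The projection commutes with the group action. Hence $\pi'$ satisfies (a), and it satisfies (b) with the parameters $(\nu_v-t_v,mt_v)$. It satisfies (c) by Proposition \ref{prop:unram}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:unitary}]
We show by induction that \eqref{eq:parameter} is the parameter of a good representation. For $n=1$ we take the character $\xi_{x_1}$ of Lemma \ref{lem:xi}.

Suppose the claim holds for $n=m$, and let $x\in\Z^{m+1}$. Apply it to the vector $(x_j-x_{m+1})_{j\leq m}$, and then apply Lemma \ref{lem:step}. We get a good representation of $G_{m+1}$ with parameter
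\[ \kappa(x_j-x_{m+1})+(2j-m-2)t,\qquad 1\leq j\leq m+1. \]
Its twist by $\xi_{x_{m+1}}\circ\det$ is good and has the parameter \eqref{eq:parameter}.
\end{proof}

\subsection{Orthogonal groups}

Let $k$ be totally real. Let $V$ be an anisotropic quadratic space over $k$ of dimension $2m+1=p+q$, with $p>q\geq1$. Assume that $V$ has signature $(p,q)$ at $v_0$ and is definite at the other real places. We identify $\fa^*$ with $\R^q$, and put $w_j=2m+1-2j$ for $1\leq j\leq m$.

\begin{proposition}\label{prop:orthogonal}
There are $\kappa>0$, $t\in\R$, and a congruence manifold defined by $\SO(V)$ which realizes $(\kappa x_j+w_jt)_{j\leq q}$ for every $x\in\Z^q$.
\end{proposition}

\begin{proof}
Let $S$ be a nonempty finite set of finite places which contains those where $\SO(V)$ is not split. By weak approximation, choose a Salem extension $L/k$ and a totally imaginary quadratic extension $L'/k$ in which no place of $S$ splits.

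There is a Hecke character $\mu$ of $L$ which restricts to $\eta$, equals $z/|z|$ at each complex place, and equals $(|\cdot|^{it},|\cdot|^{-it})$ over $v_0$ for some $t\in\R$. To find it, take any extension of $\eta$ and multiply it by $\xi(z/\bar z)$ for a suitable character $\xi$ of $[G_1]$. This is possible because the maximal compact subgroup of $G_1(k_\infty)$ embeds in $[G_1]$, so the restriction of $\xi$ to it can be prescribed. In the same way, choose a Hecke character $\mu'$ of $L'$ which extends the quadratic character of $L'/k$ and equals $z/|z|$ at every infinite place.

For $x\in\Z^q$ put
\[ \chi_j(z)=\begin{cases}\mu(z)^{w_j}\,\beta_j(z/\bar z)\,\xi_{x_j}(z/\bar z)&\text{if }j\leq q,\\
\mu'(z)^{w_j}\,\beta_j(z/\bar z)&\text{if }j>q.\end{cases} \]
Here $\xi_{x_j}$ is as in Lemma \ref{lem:xi}, and the $\beta_j$ are finite order Hecke characters of $L$ or $L'$ which are trivial at infinity and independent of $x$. The components of $\chi_j$ at nonsplit places do not depend on $x$. For $v\in S$, the local norm one groups have infinitely many characters of finite order. By Theorem \ref{thm:GW}(ii), we can therefore choose the $\beta_j$ so that the $I(\chi_j)_v$ are supercuspidal and distinct for each $v\in S$. As $w_j$ is odd, $I(\chi_j)$ has trivial central character.

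We apply Theorem \ref{thm:AMF} to the $I(\chi_j)$. The numbers $w_j/2$ are the coordinates of the half sum of positive roots of $\SO(2m+1)$. At a real place $v\neq v_0$, the packet therefore consists of the trivial representation. At $v_0$, the summands with $j>q$ form the parameter of the trivial representation of $\SO(p-q)$. The packet consists of the constituents of the representation induced from the character
\[ |\cdot|^{i\nu_1}\otimes\dots\otimes|\cdot|^{i\nu_q}\otimes1,\qquad\nu_j=\kappa x_j+w_jt, \]
of the minimal Levi subgroup $(\R^\times)^q\times\SO(p-q)$. Let $\pi_{v_0}$ be the spherical constituent.

Fix $u\in S$. At the other finite places choose any $\pi_v\in\Pi_v$, unramified whenever possible. By Theorem \ref{thm:AMF}(ii) and (iii), we can choose $\pi_u$ so that $\prod_ve(\pi_v)=1$. Then $\otimes\pi_v$ is automorphic.

These representations are unramified outside a set of places independent of $x$. At a finite place which does not split in $L$, the packet is independent of $x$. At one which splits, its members are constituents of representations induced from $\chi_{1,v}\otimes\dots\otimes\chi_{q,v}$ and a member of a fixed finite packet. Varying $x$ changes these data by unramified twists. The family thus has bounded level, and Lemma \ref{lem:level} applies.
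\end{proof}

\section{Large multiplicities}\label{s:mult}

We can now prove the three theorems by counting realized parameters on spheres. We use two elementary lemmas.

\begin{lemma}\label{lem:rotation}
Let $\Lambda$ be a lattice in a Euclidean space. Suppose that $\Lambda$ has an isometry $\sigma$ with an eigenvalue $\zeta$ which is a primitive $e$-th root of unity, where $e\geq3$. Then there are $R_j\to\infty$ with $\log R_j\ll j\log j$ such that at least $2^j$ vectors of $\Lambda$ have squared length $R_j$.
\end{lemma}

\begin{proof}
The kernel in $\Lambda$ of the $e$-th cyclotomic polynomial in $\sigma$ is a nonzero torsion-free $\Z[\zeta]$-module. Fix a nonzero $\nu$ in it. The adjoint of $\alpha\in\Z[\zeta]$ is $\bar\alpha$. So if $\alpha\bar\alpha=N\in\Z$, then $|\alpha\nu|^2=N|\nu|^2$.

Let $h$ be the class number of $\Q(\zeta)$, and let $p_1<p_2<\cdots$ be the primes congruent to $1$ modulo $e$. Write $(p_i)=\mathfrak b_i\bar{\mathfrak b}_i$ with coprime factors, and $\mathfrak b_i^h=(\beta_i)$. The element $\alpha_i=p_i^h\beta_i/\bar\beta_i$ generates $\mathfrak b_i^{2h}$ and satisfies $\alpha_i\bar\alpha_i=p_i^{2h}$.

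Choosing one of $\alpha_i,\bar\alpha_i$ for each $i\leq j$ and multiplying gives $2^j$ elements $\alpha$ which generate distinct ideals. All satisfy $\alpha\bar\alpha=(p_1\cdots p_j)^{2h}$. The prime number theorem for progressions gives $\log(p_1\cdots p_j)\ll j\log j$.
\end{proof}

\begin{lemma}\label{lem:forms}
Let $r(N)$ be the number of representations of $N$ by a positive definite integral quadratic form in $s\geq2$ variables. Then $r$ is unbounded and $\limsup r(N)/N^{(s-2)/2}>0$.
\end{lemma}

\begin{proof}
The second claim follows from $\sum_{N\leq B}r(N)\sim cB^{s/2}$ with $c>0$, and it implies the first when $s\geq3$. When $s=2$, the restriction of the form to some sublattice is a multiple of the norm form on the ring of integers of an imaginary quadratic field. The construction of the elements $\alpha$ in Lemma \ref{lem:rotation}, applied to primes which split in that field, shows that $r$ is unbounded.
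\end{proof}

\begin{proof}[Proof of Theorem \ref{main:SLn}]
Use the notation of Section \ref{ss:unitary}. Let $M$ be the manifold given by Lemma \ref{lem:level} for $G_n$ and the finite part of $K_n$. It is a closed quotient of $\SL_n(\R)/\SO(n)$. Scale the metric so that $\fa^*=\{\nu\in\R^n\mid\sum\nu_j=0\}$ has the standard norm. Then $\rho_j=(n+1-2j)/2$.

Let $x\in\Z^n$ satisfy $\sum x_j=\sum jx_j=0$. Then $x\in\fa^*$ and $x$ is orthogonal to $\rho$. By Proposition \ref{prop:unitary}, $M$ realizes $\nu=\kappa x-2t\rho$, and
\[ |\rho|^2+|\nu|^2=(1+4t^2)|\rho|^2+\kappa^2|x|^2. \]
Lemma \ref{lem:count} gives the stated inequality with $c_0=(1+4t^2)|\rho|^2$ and $c_1=\kappa^2$. The vectors $x$ form a lattice of rank $n-2$, so Lemma \ref{lem:forms} gives the claims about growth.

The field $k$ is the adjoint trace field of $\pi_1(M)$, which is a commensurability invariant. By Lemma \ref{lem:field}, varying $A$ gives infinitely many commensurability classes.
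\end{proof}

\begin{proof}[Proof of Theorem \ref{main:division}]
(i) By Theorem \ref{thm:GW}(i) with $S=\Ram(D)$, there is a cyclic extension $L/k$ to which Proposition \ref{prop:division} applies. A generator of $\mathrm{Gal}(L/k)$ cyclically permutes the $n$ coordinates over each infinite place of $k$. It is thus an isometry of $\Lambda(L/k)$ with a primitive $n$-th root of unity as an eigenvalue. By Lemmas \ref{lem:count} and \ref{lem:rotation}, there are eigenvalues $\lambda_j\to\infty$ with multiplicity at least $2^j/|W|$ and $\log\lambda_j\ll j\log j$. This gives \eqref{eq:divisor}.

(ii) Let $L$ be a totally real cyclic extension of $\Q$ of degree $2r$, and let $k$ be its subfield of degree $r$. By the Chebotarev density theorem, infinitely many primes of $k$ are inert in $L$. Choose two of them, and let $D$ be the quaternion algebra ramified exactly at these. Then Proposition \ref{prop:division} applies, and $X=(\H^2)^r$.

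A generator of $\mathrm{Gal}(L/\Q)$ acts on $\Lambda(L/k)$ as an isometry with characteristic polynomial $y^r+1$. It has a primitive $2r$-th root of unity as an eigenvalue, and \eqref{eq:divisor} follows as in (i).

The commensurability class determines $\Ram(D)$ up to automorphisms of $k$, so varying the two primes gives infinitely many classes. This device, of keeping a field fixed while moving the ramification among its nonsplit primes, is used for geodesic lengths in \cite[\S12.2]{MR} and \cite{CM}.

(iii) Let $k=\Q(\sqrt2,\sqrt3)$ and $L=k\big(\sqrt{(2+\sqrt2)(3+\sqrt3)}\big)$. This is the classical totally real Galois extension of $\Q$ with quaternion group $Q_8$, and $k$ is the fixed field of the center. Choose $D$ as in (ii).

The group $Q_8$ acts on $\Lambda(L/k)$ by isometries, and its central involution acts as $-1$. So $\Lambda(L/k)$ is a torsion-free module over the ring of Hamilton quaternions with integer coordinates, and $|\alpha\nu|^2=\alpha\bar\alpha\,|\nu|^2$. Fix a nonzero $\nu\in\Lambda(L/k)$. By Jacobi's four square theorem, for odd $N$ there are at least $8N$ such quaternions $\alpha$ with $\alpha\bar\alpha=N$. Here $|\rho|^2=4\cdot\frac14=1$ and $|W|=16$, so Lemma \ref{lem:count} gives
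\[ \mult_M(1+|\nu|^2N)\geq N/2. \qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main:SO}]
By Margulis's arithmeticity theorem \cite{Margulis} and the classification of groups of type $B_m$, the given manifold is commensurable with the congruence manifolds defined by some $\SO(V)$ as in Proposition \ref{prop:orthogonal}. Let $M$ be a common finite cover of the given manifold and the one in that proposition. Eigenfunctions pull back, so $M$ realizes $\nu=(\kappa x_j+w_jt)_{j\leq q}$ for all $x\in\Z^q$.

The vectors $x$ with $\sum_{j\leq q}w_jx_j=0$ form a lattice of rank $q-1\geq2$. For these $x$, up to the scale of the metric,
\[ |\nu|^2=t^2\sum_{j\leq q}w_j^2+\kappa^2|x|^2. \]
The theorem follows from Lemmas \ref{lem:count} and \ref{lem:forms}.
\end{proof}

\begin{thebibliography}{AGI$^+$24}

\bibitem[AC89]{AC} J. Arthur and L. Clozel, \emph{Simple algebras, base change, and the advanced theory of the trace formula}, Ann. of Math. Stud. 120, Princeton Univ. Press, 1989.

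\bibitem[AGI$^+$24]{AGIKMS} H. Atobe, W. T. Gan, A. Ichino, T. Kaletha, A. M\'inguez, and S. W. Shin, \emph{Local intertwining relations and co-tempered $A$-parameters of classical groups}, arXiv:2410.13504.

\bibitem[Art13]{Arthur} J. Arthur, \emph{The endoscopic classification of representations: orthogonal and symplectic groups}, Amer. Math. Soc. Colloq. Publ. 61, 2013.

\bibitem[AT68]{AT} E. Artin and J. Tate, \emph{Class field theory}, Benjamin, 1968.

\bibitem[Bad08]{Badulescu} A. I. Badulescu, \emph{Global Jacquet--Langlands correspondence, multiplicity one and classification of automorphic representations}, Invent. Math. 172 (2008), 383--438.

\bibitem[B\'er77]{Berard} P. B\'erard, \emph{On the wave equation on a compact Riemannian manifold without conjugate points}, Math. Z. 155 (1977), 249--276.

\bibitem[BP24]{BP} A. Bartel and A. Page, \emph{Vign\'eras orbifolds: isospectrality, regulators, and torsion homology}, arXiv:2407.07240.

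\bibitem[CM25]{CM} M. Chu and P. G. P. Murillo, \emph{Salem numbers and commensurability classes of arithmetic hyperbolic manifolds}, arXiv preprint, 2025.

\bibitem[GJ72]{GJ} R. Godement and H. Jacquet, \emph{Zeta functions of simple algebras}, Lecture Notes in Math. 260, Springer, 1972.

\bibitem[GM02]{GM} B. H. Gross and C. T. McMullen, \emph{Automorphisms of even unimodular lattices and unramified Salem numbers}, J. Algebra 257 (2002), 265--290.

\bibitem[GQT14]{GQT} W. T. Gan, Y. Qiu, and S. Takeda, \emph{The regularized Siegel--Weil formula (the second term identity) and the Rallis inner product formula}, Invent. Math. 198 (2014), 739--831.

\bibitem[GR91]{GR} S. Gelbart and J. Rogawski, \emph{$L$-functions and Fourier--Jacobi coefficients for the unitary group $U(3)$}, Invent. Math. 105 (1991), 445--472.

\bibitem[Hel84]{Helgason} S. Helgason, \emph{Groups and geometric analysis}, Academic Press, 1984.

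\bibitem[Hen12]{Henniart} G. Henniart, \emph{Induction automorphe globale pour les corps de nombres}, Bull. Soc. Math. France 140 (2012), 1--17.

\bibitem[HKS96]{HKS} M. Harris, S. Kudla, and W. J. Sweet, \emph{Theta dichotomy for unitary groups}, J. Amer. Math. Soc. 9 (1996), 941--1004.

\bibitem[Hum15]{Humphries} P. Humphries, \emph{Spectral multiplicity for Maa\ss{} newforms of non-squarefree level}, arXiv:1502.06885.

\bibitem[Ich07]{Ichino} A. Ichino, \emph{On the Siegel--Weil formula for unitary groups}, Math. Z. 255 (2007), 721--729.

\bibitem[Ish24]{Ishimoto} H. Ishimoto, \emph{The endoscopic classification of representations of non-quasi-split odd special orthogonal groups for generic parameters}, Int. Math. Res. Not. IMRN (2024).

\bibitem[Kud94]{Kudla} S. Kudla, \emph{Splitting metaplectic covers of dual reductive pairs}, Israel J. Math. 87 (1994), 361--401.

\bibitem[Maa49]{Maass} H. Maass, \emph{\"Uber eine neue Art von nichtanalytischen automorphen Funktionen und die Bestimmung Dirichletscher Reihen durch Funktionalgleichungen}, Math. Ann. 121 (1949), 141--183.

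\bibitem[Mar91]{Margulis} G. A. Margulis, \emph{Discrete subgroups of semisimple Lie groups}, Springer, 1991.

\bibitem[MR03]{MR} C. Maclachlan and A. W. Reid, \emph{The arithmetic of hyperbolic 3-manifolds}, Grad. Texts in Math. 219, Springer, 2003.

\bibitem[MVW87]{MVW} C. M{\oe}glin, M.-F. Vign\'eras, and J.-L. Waldspurger, \emph{Correspondances de Howe sur un corps $p$-adique}, Lecture Notes in Math. 1291, Springer, 1987.

\bibitem[O'M63]{OMeara} O. T. O'Meara, \emph{Introduction to quadratic forms}, Springer, 1963.

\bibitem[Sar03]{Sarnak} P. Sarnak, \emph{Spectra of hyperbolic surfaces}, Bull. Amer. Math. Soc. 40 (2003), 441--478.

\bibitem[SV07]{SV} L. Silberman and A. Venkatesh, \emph{On quantum unique ergodicity for locally symmetric spaces}, Geom. Funct. Anal. 17 (2007), 960--998. Section numbers refer to arXiv:math/0407413.

\end{thebibliography}

\end{document}
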